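# Ergodicity of the hyperbolic $\Phi^4_2$ model on the plane up to the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the renormalised cubic damped wave equation with space-time white noise on $\mathbb R^2$. Throughout the high-temperature phase, we prove that it has a unique tempered stationary law. We also prove convergence to this law, locally in total variation, from initial laws that may be singular with respect to it. The rate is $\exp(-ct/\log t)$ under a polynomial growth condition on the initial law. The main step is an entropy decay estimate that is uniform in the volume. The results hold for every $P(\Phi)_2$ model with a volume-uniform log-Sobolev inequality.

## 1. Introduction

### 1.1 Setting

Let $A=1-\Delta$, and let $P$ be a real polynomial of degree $2k\ge4$ with positive leading coefficient. On $\mathbb R^2$ or on $\mathbb T_L=(\mathbb R/L\mathbb Z)^2$, $L\ge1$, consider
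$$
(\partial_t^2+\partial_t+A)u+{:}P'(u){:}=\sqrt2\,\xi,\qquad \mathbf u=(u,\partial_tu), \tag{1}
$$
where $\xi$ is space-time white noise.

Let $\mu^0$ and $\mu^0_L$ be the centred Gaussian measures with covariance $A^{-1}$ on the plane and on the torus. For a polynomial $Q$, Wick ordering means
$$
{:}Q(u){:}=\lim_{\delta\to0}\big(e^{-c_\delta\partial^2/2}Q\big)(\varrho_\delta*u). \tag{2}
$$
Here $\varrho_\delta$ is a compactly supported spatial mollifier, and $c_\delta$ is the variance of $(\varrho_\delta*\phi)(0)$ under $\mu^0$. We use the same $c_\delta$ on all domains. Put
$$
\mu_L=\mathcal Z_L^{-1}e^{-\mathcal V}\mu_L^0,\qquad \mathcal V(\phi)=\int_{\mathbb T_L}{:}P(\phi){:}.
$$
Write $\pi^0,\pi_L^0,\pi_L$ for the products of $\mu^0,\mu_L^0,\mu_L$ with spatial white noise. The transition semigroups of (1) are $\mathsf P_t$ on the plane and $\mathsf P_t^L$ on the torus. Relative entropy is denoted by $\operatorname{Ent}$.

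We make one assumption.

**(LS)** There are $\alpha>0$ and $L_0\ge 4$ such that, for all $L\ge L_0$,
$$
\operatorname{Ent}(F^2\mu_L\,|\,\mu_L)\le\frac2\alpha\,\mu_L\big(\|\nabla F\|_{L^2}^2\big)
$$
for all smooth bounded functions $F$ of finitely many Fourier modes with $\mu_L(F^2)=1$.

The $\Phi^4_2$ model is $P(x)=\frac\lambda4x^4+\frac r2x^2$, so $k=2$. Its high-temperature phase is $r>r_c(\lambda)$, where $r_c(\lambda)$ is the threshold above which the susceptibility is bounded in $L$. Bauerschmidt and Dagallier [BD, Theorem 1.1] proved that **(LS) holds for all $\lambda>0$ and $r>r_c(\lambda)$**. See [BDW, Theorem 2.9] for the continuum form.

### 1.2 Previous results

For the *parabolic* $\Phi^4_2$ equation on the plane, Bauerschmidt, Dagallier and Weber [BDW] proved uniqueness of the invariant measure up to the critical point, using the method of Holley and Stroock [HS]. Duch, Hairer, Yi and Zhao [DHYZ] treated parabolic $\Phi^4_3$ at sufficiently high temperature.

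For the wave equation (1), the best results I know are these.

- Invariant dynamics were constructed on the torus by Gubinelli, Koch, Oh and Tolomeo [GKOT], and on the plane by Oh, Tolomeo, Wang and Zheng [OTWZ].
- On the torus, Tolomeo [T] proved ergodicity, and uniqueness among invariant measures under which a negative Sobolev norm of ${:}P'(u){:}$ is integrable.
- Barashkov, Di Gesù and Laarne [BDL] proved exponential decay in $L^2(\pi_L)$ for $\Phi^4_2$, uniformly in $L$ in the high-temperature phase.
- Entropy decay for kinetic Langevin dynamics was proved by Lu [Lu] for convex potentials, and studied by Li and Lu [LL] for the lattice sine-Gordon model.

As [BDL] point out in their discussion, the $L^2$ theory on the plane only reaches initial laws with a density relative to equilibrium, whereas different extended states are typically mutually singular. They ask for convergence from more general laws, and whether the Holley–Stroock uniqueness method can be adapted to (1). We answer both questions.

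### 1.3 Results

**Theorem 1 (entropy decay).** Assume (LS). There is $c=c(P,\alpha)>0$ such that, for all $L\ge L_0$, $\nu\ll\pi_L$, $t\ge0$ and $\varepsilon\in(0,\frac12]$,
$$
\operatorname{Ent}(\nu\mathsf P_t^L\,|\,\pi_L)\le2\exp\Big(-\frac{ct}{|\log\varepsilon|^{k-1}}\Big)\operatorname{Ent}(\nu\,|\,\pi_L)+\varepsilon L^2 .
$$

In particular, initial laws with entropy $O(L^2)$ mix in time $O((\log L)^k)$. An $L^2$ estimate applied to a density of size $e^{CL^2}$ gives only $O(L^2)$. That exceeds the time $O(L)$ for which the torus and the plane agree.

Let $B_R$ be the open disc of radius $R$. Write $\|\nu-\nu'\|_R$ for the total variation distance between the restrictions of two laws to $B_R$. Call a law $\nu$ on the plane *locally regular* if its restriction to each $B_R$ has a density $e^{\ell_R}$ with respect to that of $\pi^0$.

**Theorem 2 (convergence on the plane).** Assume (LS). As $L\to\infty$, $\pi_L$ converges in every $\|\cdot\|_R$ to an invariant law $\pi_\infty$ of (1). Let $\nu$ be locally regular.

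(a) If $\nu(\ell_R>e^{aR})\to0$ as $R\to\infty$ for every $a>0$, then $\|\nu\mathsf P_t-\pi_\infty\|_t\to0$ as $t\to\infty$.

(b) If $\nu(\ell_R>R^a)\le e^{-R}$ for some $a$ and all large $R$, then for all large $t$,
$$
\|\nu\mathsf P_t-\pi_\infty\|_t\le\exp\big(-ct/(\log t)^{k-1}\big).
$$

Part (a) covers every law whose entropy on $B_R$ relative to $\pi^0$ is $e^{o(R)}$. By the Cameron–Martin formula, part (b) covers $\pi^0$ shifted by any deterministic data whose $H^1\times L^2$ norm on $B_R$ grows polynomially, such as a constant field.

The uniqueness theorem assumes neither local regularity nor translation invariance. A *stationary solution* is a jointly stationary pair $(\mathbf u,\xi)$, indexed by $t\in\mathbb R$, with these properties:

- $\mathbf u$ is continuous with values in distributions, and is adapted to a filtration for which $\xi$ is a white noise;
- the limit (2) defining ${:}P'(u){:}$ exists in probability as a space-time distribution, and (1) holds.

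Fix a small $\beta=\beta(k)>0$, as in Section 2. A stationary solution is *tempered* if $\mathbf u(0)$ is a.s. a tempered distribution and
$$
\mathbb E\int_0^1\|{:}P'(u(s)){:}\|_{H^{-\beta}(B_R)}\,ds\le e^{o(R)}\qquad(R\to\infty). \tag{3}
$$
This is the planar analogue of Tolomeo's class. It contains the stationary solution with law $\pi_\infty$, by the known volume-uniform moment bounds on Wick powers [OTWZ; BL, Theorem 3.17].

**Theorem 3 (uniqueness).** Assume (LS). Every tempered stationary solution of (1) on $\mathbb R^2$ satisfies $\mathbf u(0)\sim\pi_\infty$.

All three theorems thus hold for $\Phi^4_2$ at every coupling $\lambda>0$ and every $r>r_c(\lambda)$. I do not know whether the logarithm in Theorem 2(b) can be removed. Smooth deterministic initial data are not covered by Theorem 2.

### 1.4 Method

The balance of scales resembles that of Huang and Li [HL], who treat finite-dimensional Langevin diffusions with superlinear forces. They localise at a large scale and tune a transport cost to the Lipschitz bound of the force at that scale. A Lyapunov weight pays for what lies beyond it. As the scale grows, the gain outside beats the loss inside, so no smallness condition is needed.

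Here the scale is a frequency $N$, and relative entropy plays the role of the Lyapunov weight. Below frequency $N$, the force has one-sided Lipschitz constant $K\asymp(\log N)^{k-1}$. The transport cost $KW_2^2$ then produces a decay rate of order $1/K$. The frequencies above $N$ cost only $N^{-\kappa}$ times the sum of entropy and volume. The argument closes because $N^{-\kappa}\ll1/K$.

In place of the reflection coupling of [HL], I use Lu's computation with the Brenier map [Lu]. To handle nonconvexity, I apply it to the minimising-movement functional of [JKO]. Section 4 uses Nelson's cutoff argument in the variational form of [BG]. The control in Section 7 follows [T].

## 2. Standard facts

Unless stated otherwise, $c$ and $C$ depend only on $P$ and $\alpha$. Put $\mathcal H^s=H^s\times H^{s-1}$. Norms on $B_R$ are restriction norms. We use the following well-posedness theory [GKOT; T, Section 3; OTWZ].

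**(F1) Local theory.** The linear propagator $S(t)$ has propagation speed one, and norm at most $Ce^{-t/2}$ on each $\mathcal H^s$. Solutions have the form $u=\Psi+v$. Here $\Psi$ solves the linear stochastic equation, $\mathbf v$ is continuous in $\mathcal H^{1-\beta}_{\rm loc}$, and
$$
(\partial_t^2+\partial_t+A)v+\mathcal N(\Psi,v)=0,\qquad \mathcal N(\Psi,v)=\sum_{j\ge0}\frac{{:}\Psi^j{:}}{j!}P^{(j+1)}(v). \tag{4}
$$
Solutions of (4) are unique in each backward light cone. For the stationary $\Psi$, which has law $\pi^0$, the Wick powers are continuous in $W^{-\beta/4,\infty}_{\rm loc}$. Their norms on unit space-time boxes have all moments.

We take $\beta$ so small that products of up to $2k-1$ functions in $H^{1-\beta}$ lie in $H^{\beta/2}$. Let $\chi_R$ be a standard cutoff, equal to one on $B_R$ and supported in $B_{R+1}$. Suppose $\Lambda\ge R\ge2$ bounds the norms on $B_{R+2}$ of $v_1,v_2$ in $H^{1-\beta}$ and of the Wick powers in $W^{-\beta/4,\infty}$. The usual product estimates give
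$$
\|\chi_R[\mathcal N(\Psi,v_1)-\mathcal N(\Psi,v_2)]\|_{H^{-\beta/2}}\le\Lambda^C\|v_1-v_2\|_{H^{1-\beta}(B_{R+2})}. \tag{5}
$$

**(F2) The torus.** For $\pi_L^0$-a.e. initial datum, the solution is a.s. global, and $\pi_L$ is invariant.

Let $\Pi_n$ project onto frequencies of size at most $n$. Let $E_n$ be its range, with the $L^2$ inner product. Let $\mu_n^0$ be the image of $\mu_L^0$ under $\Pi_n$, and let $\sigma_n\le C\log(2+n)$ be its pointwise variance. Define
$$
d_L=\sum_{m\in\mathbb Z^2\setminus\{0\}}A^{-1}_{\mathbb R^2}(0,mL),\qquad \widetilde P=e^{d_L\partial^2/2}P,\qquad P_n=e^{-\sigma_n\partial^2/2}\widetilde P .
$$
The polynomial $\widetilde P$ converts (2) to torus Wick ordering. It has the same leading term as $P$, and its coefficients are bounded uniformly in $L\ge1$. On $E_n$ put
$$
\mathcal V_n(\phi)=\int P_n(\phi),\qquad U_n=\tfrac12\|\phi\|_{H^1}^2+\mathcal V_n,\qquad \mu_n=\mathcal Z_n^{-1}e^{-\mathcal V_n}\mu_n^0 .
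$$
The Galerkin approximation of (1) is the kinetic Langevin diffusion with potential $U_n$. Started from the projection of data with law $\pi_L^0$, it converges in probability to the solution of (1). For fixed $L$, Nelson's estimate gives $e^{-\mathcal V_n\circ\Pi_n}\to e^{-\mathcal V}$ in $L^p(\mu_L^0)$ for all $p<\infty$.

**(F3) Locality.** By (F1), the solution in the cone $\{|x|+t<R\}$ is a function of the data on $B_R$ and the noise in the cone. It is the same function on the plane and on $\mathbb T_L$ for $L\ge4R$. The restrictions of $\pi^0$ and $\pi_L^0$ to $B_R$ are equivalent for large $R$ (see the proof of Lemma 9). Hence (F2) gives global solutions on the plane for every locally regular initial law.

## 3. A finite-dimensional criterion

Let $U$ be a polynomial of degree $2k$ on $\mathbb R^d$ with $\liminf_{|x|\to\infty}U(x)/|x|^{2k}>0$. Let $\mu\propto e^{-U}$ and $\pi=\mu\otimes N(0,I)$, and consider
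$$
dX_t=V_t\,dt,\qquad dV_t=-(\nabla U(X_t)+V_t)\,dt+\sqrt2\,dW_t .
$$
Write $h(t)$ for the entropy of the law of $(X_t,V_t)$ relative to $\pi$. Given $K\ge1$, define
$$
D(y,x)=U(y)-U(x)-\nabla U(x)\cdot(y-x),
$$
$$
\mathcal F(q)=\inf_\rho\big\{KW_2^2(q,\rho)+\operatorname{Ent}(\rho|\mu)\big\}.
$$
Then $0\le\mathcal F(q)\le\operatorname{Ent}(q|\mu)$. The infimum is attained, because entropy has weakly compact sublevel sets and $W_2$ is lower semicontinuous.

**Proposition 4.** Let $\theta\in(0,\frac12)$, $b\ge0$ and $M\ge1$. Assume:

(i) Whenever $X\sim q$ and $Y$ have laws of finite entropy relative to $\mu$,
$$
\mathbb E D(Y,X)\ge-K\,\mathbb E|X-Y|^2-\theta\operatorname{Ent}(q|\mu)-b .
$$

(ii) For every probability measure $q\le M\mu$,
$$
\mathcal F(q)\le(1-2\theta)\operatorname{Ent}(q|\mu)+b .
$$

If the initial law is at most $M\pi$, then, with a universal $c_0>0$,
$$
h(t)\le2e^{-c_0\theta t}h(0)+8b/\theta .
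$$

*Proof.* The law remains at most $M\pi$ at all times. Split $h=h_x+h_v$, where $h_x$ is the entropy of the position marginal and $h_v$ is the mean conditional entropy of the velocity. The standard entropy dissipation inequality and the Gaussian log-Sobolev inequality show that $h$ is nonincreasing and
$$
2\int_0^\infty h_v\,dt\le h(0). \tag{6}
$$

*Step 1: smoothing.* Let $\zeta$ be independent of the process, with density proportional to $e^{-\sqrt{1+|x|^2}}$. For $\eta\in(0,1)$, let $q_t^\eta$ be the density of $X_t^\eta=X_t+\eta\zeta$. Conditionally on $X_t^\eta=x$, let $\bar V$ and $\Theta$ be the mean and covariance of $V_t$, and let $\bar F$ be the mean of $\nabla U(X_t)$.

The density $\varphi$ of $\eta\zeta$ satisfies $|\nabla^j\varphi|\le C_{j,\eta}\varphi$ and
$$
e^{-|y|/\eta}\le\varphi(x-y)/\varphi(x)\le e^{|y|/\eta}.
$$
Since $\pi$ has all exponential moments, $\bar V$, $\Theta$, $\bar F$ and $\nabla\log q_t^\eta$ are smooth and bounded, with bounded derivatives in $(t,x)$. Time derivatives are computed by Itô's formula, which also gives, with $q=q^\eta_t$,
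$$
\partial_tq+\operatorname{div}(q\bar V)=0,\qquad (\partial_t+\bar V\cdot\nabla)\bar V=-\bar F-\bar V-q^{-1}\operatorname{div}(q\Theta). \tag{7}
$$
Convolution decreases $\int q\log q$, so
$$
\operatorname{Ent}(q_t^\eta|\mu)\le h_x(t)+O(\eta). \tag{8}
$$
Throughout this proof, $O(\eta)$ may depend on $U$ and $M$ but is uniform in $t$.

*Step 2: an upper barrier.* Put $f(t)=\mathcal F(q_t^\eta)$. Fix $t_0$ and write $q=q_{t_0}^\eta$. Let $\rho$ attain $\mathcal F(q)$, and let $T$ be the Brenier map from $q$ to $\rho$. Let $\Phi_t$ be the flow of $\bar V$ with $\Phi_{t_0}=\mathrm{id}$. It carries $q$ to $q_t^\eta$, so
$$
f(t)\le B(t):=K\int|\Phi_t(x)-T(x)|^2q\,dx+\operatorname{Ent}(\rho|\mu),
$$
with equality at $t_0$.

On a compact time interval, $B''$ is bounded uniformly in $t_0$. Thus $f$, the infimum of these barriers, is semiconcave. Its distributional second derivative is therefore at most its a.e. second derivative. At a.e. $t_0$ we have $f'=B'$ and $f''\le B''$.

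By (7),
$$
\frac{(B''+B')(t_0)}{2K}=\int\big[|\bar V|^2+\bar F\cdot(T-x)\big]q+\int(T-x)\cdot\operatorname{div}(q\Theta).
$$
The map $T$ is the gradient of a convex function on $\mathbb R^d$. Its distributional derivative dominates its a.e. derivative $\nabla T\ge0$ as a matrix-valued measure. Since $\Theta\ge0$, integration by parts bounds the last integral by
$$
\int\big[\operatorname{tr}\Theta-\operatorname{tr}(\Theta\nabla T)\big]q .
$$
A cutoff at infinity can be removed here because $T\in L^2(q)$ and $|q\Theta|+|\operatorname{div}(q\Theta)|\le C_\eta q$.

*Step 3: entropy.* Applying $z\ge1+\log z$ to eigenvalues gives
$$
\operatorname{tr}(\Theta\nabla T)\ge d+\log\det\Theta+\log\det\nabla T .
$$
Among laws with given mean and covariance, the Gaussian minimises entropy relative to $N(0,I)$. Also, the law of $V_t$ given $X_t^\eta$ is a mixture of its laws given $X_t$. Hence
$$
\int\big[|\bar V|^2+\operatorname{tr}\Theta-d-\log\det\Theta\big]q\le2h_v .
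$$
The a.e. Monge–Ampère equation $q=\rho(T)\det\nabla T$ [V, Theorem 4.8] gives
$$
-\int q\log\det\nabla T=\operatorname{Ent}(\rho|\mu)-\operatorname{Ent}(q|\mu)-\int[U(T)-U]\,q .
$$
Finally, $\|\bar F-\nabla U\|_{L^2(q)}=O(\eta)$, and $W_2(q,\rho)$ is bounded by (8). Combining these facts,
$$
\frac{(B''+B')(t_0)}{2K}\le2h_v+\operatorname{Ent}(\rho|\mu)-\operatorname{Ent}(q|\mu)-\int D(T(x),x)\,q+O(\eta).
$$
Now apply (i). The term $KW_2^2(q,\rho)$ that it produces combines with $\operatorname{Ent}(\rho|\mu)$ to give exactly $f$. So, in the sense of distributions,
$$
\frac{f''+f'}{2K}\le2h_v+f-(1-\theta)\operatorname{Ent}(q_t^\eta|\mu)+b+O(\eta). \tag{9}
$$

*Step 4: time averaging.* Fix $\chi\in C_c^\infty((0,1))$ with $0\le\chi\le1$ and $\int\chi\ge\frac12$. Test (9) against $\chi(t/t_1)$, where $t_1\ge1$. Since $0\le f\le h(0)+O(\eta)$, the left side is at least $-C_0h(0)-O(\eta)$, with $C_0$ universal.

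As $\eta\to0$, $q_t^\eta$ converges in $W_2$ to the law of $X_t$. By (ii) and lower semicontinuity of entropy,
$$
\limsup_{\eta\to0}f(t)\le(1-2\theta)h_x+b,\qquad\liminf_{\eta\to0}\operatorname{Ent}(q_t^\eta|\mu)\ge h_x .
$$
Fatou's lemma, the bound $2h_v-\theta h_x\le3h_v-\theta h$, and (6) give
$$
-C_0h(0)\le\int\chi(t/t_1)\,(2h_v-\theta h_x+2b)\,dt\le\tfrac32h(0)-\tfrac12\theta t_1h(t_1)+2bt_1 .
$$
With $t_1=(4C_0+6)/\theta$, this reads $h(t_1)\le\frac12h(0)+4b/\theta$. Iterate. ∎

## 4. Semiconvexity up to a small error

This section does not use (LS). All constants are independent of $L\ge1$ and $n\ge N\ge2$.

Let $Z_n\sim\mu_n^0$ and $Z_N=\Pi_NZ_n$. In this section their Wick powers are taken with variances $\sigma_n$ and $\sigma_N$. Put
$$
\Xi_j={:}Z_n^j{:}-{:}Z_N^j{:},\qquad\mathcal E(w)=\|w\|_{H^1}^2+\|w\|_{L^{2k}}^{2k}.
$$

**Lemma 5.** There are $\kappa=\kappa(k)>0$ and a function $\mathcal Y\ge0$ of $Z_n$, with $\mathbb E\mathcal Y\le CL^2$, such that the following holds. Let $w,\psi\in E_n$ and $\mathcal A=L^2+\mathcal E(w)+\mathcal E(\psi)$. Let $m$ be a monomial in $(w,\psi)$ of degree at most $2k-1$. Then, for $1\le j\le2k$ and $\delta>0$,
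$$
\Big|\int{:}Z_n^j{:}\,m\Big|\le\delta\mathcal A+C_\delta\mathcal Y,\qquad\Big|\int\Xi_j\,m\Big|\le CN^{-\kappa}(\mathcal A+\mathcal Y).
$$

*Proof.* Take $s=1/(2k)$ and $p=2k^2$, and let $p'$ be the conjugate exponent. Write $z=(w,\psi)$, $z_y=z(\cdot+y)$ and $G=1+|z|+|z_y|$. Then
$$
|m(z_y)-m(z)|\le CG^{2k-1-1/k}|z_y-z|^{1/k}.
$$
We have $\frac1{p'}=\frac{2k-1-1/k}{2k}+\frac1{2k}$ and $\|z_y-z\|_2\le|y|\,\|\nabla z\|_2$. Hölder's inequality therefore gives
$$
\|m(z_y)-m(z)\|_{p'}\le C|y|^{1/k}\mathcal A^{1/p'},\qquad\|m\|_{p'}\le C\mathcal A^{1/p'}.
$$
Insert these bounds in $A^{s/2}m=c_s\int_0^\infty(m-e^{-tA}m)\,t^{-1-s/2}dt$. Since $s<1/k$,
$$
\|A^{s/2}m\|_{p'}\le C\mathcal A^{1/p'}. \tag{10}
$$

Write $\langle\omega\rangle=(1+|\omega|^2)^{1/2}$ for $\omega\in\frac{2\pi}L\mathbb Z^2$. By Wick's formula,
$$
\mathbb E|A^{-s/2}\Xi_j(x)|^2=\frac{j!}{L^{2j}}\sum_{N<\max_i|\omega_i|\le n}\langle\omega_1+\dots+\omega_j\rangle^{-2s}\prod_{i=1}^j\langle\omega_i\rangle^{-2}\le CN^{-s/j}. \tag{11}
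$$
For the last bound, insert the factor $N^{-s/j}\prod_i\langle\omega_i\rangle^{s/j}\ge1$. Then use Young's convolution inequality for $L^{-2}$ times counting measure, with $\langle\cdot\rangle^{-2+s/j}\in\ell^{4j/(4j-3s)}$ and $\langle\cdot\rangle^{-2s}\in\ell^{4/(3s)}$. Both norms are bounded uniformly in $L\ge1$. The same computation gives $\mathbb E|A^{-s/2}{:}Z_n^j{:}(x)|^2\le C$.

Set $\kappa=s/(4k)$ and
$$
\mathcal Y=\sum_{j=1}^{2k}\Big(\|A^{-s/2}{:}Z_n^j{:}\|_p^p+\|N^\kappa A^{-s/2}\Xi_j\|_p^p\Big).
$$
Gaussian hypercontractivity gives $\mathbb E\mathcal Y\le CL^2$. Both claims follow from (10) and the inequalities of Hölder and Young. ∎

Integrating these pointwise second-moment bounds in $x$ also gives
$$
\|\mathcal V\|_{L^2(\mu_L^0)}\le CL^2,\qquad\|\mathcal V-\mathcal V_n\circ\Pi_n\|_{L^2(\mu_L^0)}\le CL^2n^{-\kappa}. \tag{12}
$$

**Proposition 6.** Let $D$ be defined from $U=U_n$. There is $N_0=N_0(P)$ such that, for $n\ge N\ge N_0$ and any $X\sim q$, $Y$ whose laws have finite entropy relative to $\mu_n$,
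$$
\mathbb ED(Y,X)\ge-C(\log N)^{k-1}\,\mathbb E\|X-Y\|_2^2-CN^{-\kappa}\big(L^2+\operatorname{Ent}(q|\mu_n)\big).
$$
Moreover, $\log\mathcal Z_L\le CL^2$.

*Proof.* Finite entropy implies that $X$ and $Y$ have moments of order $2k$, so all expectations below are finite. By Talagrand's Gaussian transport inequality and gluing of couplings, we may write $X=Z_n+w$ with
$$
\tfrac12\mathbb E\|w\|_{H^1}^2\le\operatorname{Ent}(q|\mu_n^0).
$$
Expand
$$
P_n(Z_n+w)=\widetilde P(w)+\sum_{j\ge1}\frac{{:}Z_n^j{:}}{j!}\widetilde P^{(j)}(w).
$$
Since $\widetilde P(w)\ge cw^{2k}-C$, Lemma 5 with $\psi=0$ and small $\delta$ gives
$$
\operatorname{Ent}(q|\mu_n)-\log\mathcal Z_n=\operatorname{Ent}(q|\mu_n^0)+\mathbb E\mathcal V_n(X)\ge c\,\mathbb E\mathcal E(w)-CL^2 .
$$
Taking $q=\mu_n$ and letting $n\to\infty$ proves the bound on $\mathcal Z_L$. Jensen's inequality gives $\log\mathcal Z_n\ge-CL^2$, so in general
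$$
\mathbb E\mathcal E(w)\le C\big(L^2+\operatorname{Ent}(q|\mu_n)\big). \tag{13}
$$

Put $\psi=Y-X$. Taylor's formula gives
$$
D(Y,X)=\tfrac12\|\psi\|_{H^1}^2+\int_0^1(1-\tau)\int P_n''(Z_n+w+\tau\psi)\,\psi^2\,dx\,d\tau .
$$
We lower the cutoff in the Gaussian part only:
$$
P_n''(Z_n+y)=P_N''(Z_N+y)+\sum_{j\ge1}\frac{\Xi_j}{j!}\widetilde P^{(j+2)}(y).
$$
For the first term, Young's inequality gives $P_N''(x)\ge cx^{2k-2}-C(\log N)^{k-1}$. Also, for every real $a$,
$$
\int_0^1(1-\tau)(a+\tau\psi)^{2k-2}d\tau\ge c\,\psi^{2k-2}.
$$
Each remaining term pairs $\Xi_j$ with a polynomial in $(w,\psi)$ of degree at most $2k-1$. By Lemma 5,
$$
D(Y,X)\ge c\,\mathcal E(\psi)-C(\log N)^{k-1}\|\psi\|_2^2-CN^{-\kappa}\big(L^2+\mathcal Y+\mathcal E(w)+\mathcal E(\psi)\big).
$$
For large $N$, the total coefficient of $\mathcal E(\psi)$ is nonnegative. Take expectations and use (13). ∎

## 5. Proof of Theorem 1

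Assumption (LS) concerns $\mu_L$ rather than $\mu_n$. We first transfer the consequence that we need.

**Lemma 7.** Fix $L\ge L_0$ and $K,M\ge1$, and define $\mathcal F$ using $\mu_n$. As $n\to\infty$, uniformly over probability measures $q\le M\mu_n$,
$$
\mathcal F(q)\le\frac{2K}{2K+\alpha}\operatorname{Ent}(q|\mu_n)+o(1).
$$

*Proof.* Let $\bar\mu_n$ be the image of $\mu_L$ under $\Pi_n$. It has a smooth positive density and satisfies the log-Sobolev inequality with constant $\alpha$.

First take $\bar q\le2M\bar\mu_n$. Let $\bar q_s$ be its evolution under the overdamped Langevin semigroup of $\bar\mu_n$, and put $e(s)=\operatorname{Ent}(\bar q_s|\bar\mu_n)$. Then $\bar q_s\le2M\bar\mu_n$ and $-e'\ge2\alpha e$. The $W_2$-speed of this curve is at most $\sqrt{-e'}$; see [OV], and [GL] for a proof without curvature assumptions. The speed is therefore at most $-e'/\sqrt{2\alpha e}$, and
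$$
W_2(\bar q,\bar q_s)\le\sqrt{2/\alpha}\,\big(\sqrt{e(0)}-\sqrt{e(s)}\big).
$$
Put $\gamma=2K/(2K+\alpha)$ and choose $s$ with $e(s)=\gamma^2e(0)$. Then
$$
KW_2^2(\bar q,\bar q_s)+e(s)\le\Big(\frac{2K}\alpha(1-\gamma)^2+\gamma^2\Big)e(0)=\gamma\,e(0). \tag{14}
$$

By (12) and Nelson's estimate, $\|\mu_n-\bar\mu_n\|_{\rm TV}\le C_Ln^{-\kappa}$. By Cauchy–Schwarz, both measures give $\|\phi\|_2^4$ an expectation of at most $C_L(\log n)^2$.

Let $0\le g\le2M$ be a probability density for either measure. Using $W_2^2(\nu,\nu')\le2\int\|\phi\|_2^2\,d|\nu-\nu'|$, the normalisations of $g\mu_n$ and $g\bar\mu_n$ are at squared distance at most $C_{L,M}\,n^{-\kappa/2}\log n$. Their entropies relative to $\mu_n$ and $\bar\mu_n$ differ by $o(1)$, because $g\log g$ is bounded.

Use this comparison once to pass from $q$ to $\bar q$, and once to pass from $\bar q_s$ to a competitor $\rho$ in $\mathcal F(q)$. All terms in (14) are bounded in terms of $M$, so the total error is $o(1)$. ∎

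*Proof of Theorem 1.* Let $K=C(\log N)^{k-1}\ge1$ be the constant in Proposition 6, and put
$$
\theta=\frac{\alpha}{2(2K+\alpha)},\qquad b=CN^{-\kappa}L^2 .
$$
Choose $N=N_1\varepsilon^{-2/\kappa}$ with $N_1=N_1(P,\alpha)$ large. Since $K$ grows only logarithmically in $N$,
$$
CN^{-\kappa}\le\theta,\qquad8b/\theta\le\varepsilon L^2,\qquad\theta\ge c|\log\varepsilon|^{1-k}.
$$
For each fixed $M$ and all large $n$, Proposition 6 and Lemma 7 give hypotheses (i) and (ii) of Proposition 4. So the claimed inequality holds for the Galerkin dynamics with initial density at most $M$.

Now let $\nu=g\pi_L$, where $g$ is a bounded function of finitely many Fourier modes. Start the Galerkin dynamics from the normalisation of $g\cdot(\mu_n\otimes N(0,I))$. By (F2), the initial entropies converge to $\operatorname{Ent}(\nu|\pi_L)$. The laws at time $t$ converge weakly to $\nu\mathsf P_t^L$, and the invariant laws converge weakly to $\pi_L$. Joint lower semicontinuity of entropy proves the inequality for $\nu$.

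For a general density $g$ of finite entropy, let $g_j$ be the normalised conditional expectation of $g\wedge j$ given the modes of frequency at most $j$. Then $g_j\to g$ in $L^1(\pi_L)$. By Jensen's inequality, $\limsup_j\pi_L(g_j\log g_j)\le\pi_L(g\log g)$. Apply lower semicontinuity again. ∎

**Corollary 8.** Let $M\ge L\ge L_0$ and $t_*=C(\log M+(\log L)^k)$, with $C$ large.

(a) If $\operatorname{Ent}(\nu|\pi_L)\le2M$, then $\|\nu\mathsf P_t^L-\pi_L\|_{\rm TV}\le1/(2L)$ for $t\ge t_*$.

(b) If $\nu\le e^M\pi_L$, then $\|\nu\mathsf P_t^L-\pi_L\|_{\rm TV}\le e^{-M}+L^{-\lfloor t/t_*\rfloor}$ for $t\ge0$.

*Proof.* (a) Theorem 1 with $\varepsilon=\frac12$ brings the entropy below $L^2$ in time $C\log M$. With $\varepsilon=L^{-5}$, it then brings the entropy below $2L^{-3}$ in a further time $C(\log L)^k$. Apply Pinsker's inequality.

(b) Let $\delta_j$ be the distance at time $jt_*$. Write $\nu\mathsf P^L_{jt_*}-\pi_L=\delta_j(\nu_+-\nu_-)$, with mutually singular probability measures $\nu_\pm\le\delta_j^{-1}e^M\pi_L$. If $\delta_j\ge e^{-M}$, part (a) applies to both, so $\delta_{j+1}\le\delta_j/L$. The distance is nonincreasing in time, and the claim follows. ∎

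## 6. Proof of Theorem 2

**Lemma 9.** Let $R$ be large and $M\ge L\ge4R$. For every locally regular $\nu$, there is a probability measure $\tilde\nu\le\exp(M^{k+3})\,\pi_L$ with
$$
\|\tilde\nu-\nu\|_R\le\nu(\ell_R>M)+3e^{-M}.
$$

*Proof.* The velocity laws under $\pi^0$ and $\pi_L^0$ agree on $B_R$. The position covariances differ by
$$
J(x,y)=\sum_{m\ne0}A^{-1}_{\mathbb R^2}(x,y+mL).
$$
This kernel is smooth on $B_{R+1}\times B_{R+1}$, and its derivatives there are $O(e^{-cL})$.

The Gaussian Hilbert space of $\mu^0$ on $B_R$ is the closure of $C_c^\infty(B_R)$ in $H^{-1}(\mathbb R^2)$. On this space, $J$ has Hilbert–Schmidt norm at most
$$
\|(\chi_R\otimes\chi_R)J\|_{H^1\otimes H^1}\le Ce^{-cL}.
$$
Diagonalise $J$, with eigenvalues $\lambda_i$. The two restricted position laws become $\bigotimes_iN(0,1)$ and $\bigotimes_iN(0,1+\lambda_i)$. They are equivalent, and the density $g=d\pi^0/d\pi_L^0$ on $B_R$ satisfies
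$$
\pi^0(g)=\prod_i\frac{1+\lambda_i}{\sqrt{1+2\lambda_i}}\le2 .
$$

The torus law $e^{\ell_R}g\,\pi_L^0$ agrees with $\nu$ on $B_R$. We restrict it to three events in turn.

- Restricting to $\{\ell_R\le M\}$ removes mass $\nu(\ell_R>M)$.
- Restricting to $\{g\le e^{2M}\}$ removes at most $e^M\pi^0(g>e^{2M})\le2e^{-M}$.
- Restricting to $\{\mathcal V\le\frac12M^{k+3}\}$ removes at most $Ce^{3M}\exp(-cM^{1+1/k})\le e^{-M}$. This uses (12) and the tail bound for Gaussian chaos of degree at most $2k$.

The remaining measure has density at most $\mathcal Z_L\exp(3M+\frac12M^{k+3})$ relative to $\pi_L$, and $\log\mathcal Z_L\le CL^2$. Restore the missing mass by adding a multiple of $\pi_L$. ∎

*Proof of Theorem 2.* Let $t$ be large, $R=2t$, $L\in[8t,16t]$ and $M\ge L$. By (F3),
$$
\|\nu\mathsf P_t-\tilde\nu\mathsf P_t^L\|_t\le\|\nu-\tilde\nu\|_{2t}.
$$
Lemma 9 and Corollary 8(b), applied with $M^{k+3}$, give
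$$
\|\nu\mathsf P_t-\pi_L\|_t\le\nu(\ell_{2t}>M)+4e^{-M}+L^{-\lfloor ct/(\log M+(\log L)^k)\rfloor}. \tag{15}
$$

First take $\nu=\pi^0$, so that $\ell_R=0$, and take $M=16t$. For $L,L'\in[8t,16t]$, the triangle inequality gives
$$
\|\pi_L-\pi_{L'}\|_t\le C\exp\big(-ct/(\log t)^{k-1}\big).
$$
Summing over $t,2t,4t,\dots$ shows that $(\pi_L)$ is Cauchy in total variation on every disc. The limits are consistent and define a locally regular law $\pi_\infty$, with
$$
\|\pi_{8t}-\pi_\infty\|_t\le C\exp\big(-ct/(\log t)^{k-1}\big). \tag{16}
$$
This law is invariant. Indeed, (F3) and the invariance of $\pi_L$ give
$$
\|\pi_\infty\mathsf P_s-\pi_\infty\|_R\le2\|\pi_\infty-\pi_L\|_{R+s},
$$
and the right side tends to zero as $L\to\infty$.

Now combine (15) and (16) with $L=8t$. For (a), take $M=e^{at}$, with $a$ so small that the integer part in (15) is at least one for large $t$. For (b), take $M=\max\{(2t)^a,8t\}$. ∎

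## 7. Proof of Theorem 3

Let $(\mathbf u,\xi)$ be a tempered stationary solution, and put $F={:}P'(u){:}$. Its law is not known to have finite local entropy. We therefore construct a process of finite entropy on the torus that tracks it.

*Step 1: decomposition.* Apply Duhamel's formula from time $-T$. The term $S(T+s)\mathbf u(-T)$ has the law of $S(T+s)\mathbf u(0)$. This tends to zero in distributions as $T\to\infty$. Indeed, $\mathbf u(0)$ is tempered, while a propagated test function has linearly growing support and exponentially decaying Sobolev norms.

Hence $\mathbf u=\mathbf\Psi+\mathbf v$, where $\Psi$ is the stationary linear solution and
$$
\mathbf v(s)=-\int_{-\infty}^sS(s-s')\,(0,F(s'))\,ds'.
$$
Finite propagation speed gives
$$
\|\mathbf v(s)\|_{\mathcal H^{1-\beta}(B_R)}\le C\int_{-\infty}^se^{-(s-s')/2}\|F(s')\|_{H^{-\beta}(B_{R+s-s'})}\,ds'.
$$
By (3) and stationarity, the integral converges, $\mathbf v$ is continuous in $\mathcal H^{1-\beta}_{\rm loc}$, and
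$$
\mathbb E\sup_{0\le s\le t}\|\mathbf v(s)\|_{\mathcal H^{1-\beta}(B_{2t+2})}\le e^{o(t)}. \tag{17}
$$
Expanding (2) shows that $F=\mathcal N(\Psi,v)$. So $v$ solves (4).

*Step 2: localisation.* Let $t$ be large, and put $R=2t$, $L=8t$ and $\Lambda=e^{at}$. The small constant $a>0$ is chosen below, and the exponents $C_1,C_2,C_3$ will not depend on it.

Let $\tau$ be the first time $s\ge0$ at which
$$
\|\mathbf v(s)\|_{\mathcal H^{1-\beta}(B_{R+2})}+\sum_{j<2k}\|{:}\Psi^j{:}(s)\|_{W^{-\beta/4,\infty}(B_{R+2})}\ge\Lambda .
$$
By (17), (F1) and Markov's inequality, $\mathbb P(\tau\le t)\to0$ as $t\to\infty$.

*Step 3: the control.* Identify $\mathbb T_L$ with the square of side $L$ centred at the origin. On this torus, up to time $\tau$, solve
$$
(\partial_s^2+\partial_s+A)w=-(1-\Pi_N)G(w),\qquad\mathbf w(0)=-\chi_R\mathbf v(0),
$$
where
$$
G(w)=\chi_R\big[\mathcal N(\Psi,v+w)-\mathcal N(\Psi,v)\big].
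$$
As long as $\|w\|_{H^{1-\beta}}\le\Lambda^2$, (5) gives $\|G(w)\|_{H^{-\beta/2}}\le\Lambda^{C_1}\|w\|_{H^{1-\beta}}$. Choose $N$ by $N^{\beta/2}=\Lambda^{C_1+1}$. Then
$$
\|(1-\Pi_N)G(w)\|_{H^{-\beta}}\le\Lambda^{-1}\|w\|_{H^{1-\beta}}.
$$
By Picard iteration and Gronwall's inequality, $w$ exists, is adapted, and satisfies
$$
\|\mathbf w(s)\|_{\mathcal H^{1-\beta}}\le C\Lambda e^{-s/4},\qquad s<\tau. \tag{18}
$$
The adapted control $\mathsf g(s)=\mathbf 1_{s<\tau}\,\Pi_NG(w(s))$ therefore obeys the deterministic bound
$$
\|\mathsf g(s)\|_{L^2}\le\Lambda^{C_2}e^{-s/4}. \tag{19}
$$
On $B_R$ and before time $\tau$, the function $v+w$ has zero initial data and solves (4) with right side $\mathsf g$.

*Step 4: the process on the torus.* Apply Lemma 9 to $\pi^0$ with $M=L$, and call the resulting law $\tilde\nu$. Using extra independent randomness at time zero, choose $\tilde{\mathbf u}(0)\sim\tilde\nu$ that equals $\mathbf\Psi(0)$ on $B_R$ with probability at least $1-3e^{-L}$.

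Let $\tilde u$ solve (1) on $\mathbb T_L$ with this datum and forcing $\sqrt2\,\xi+\mathsf g$. It exists globally by Girsanov's theorem and (F2). Uniqueness in the light cone shows that, with probability tending to one,
$$
\tilde{\mathbf u}(t)=\mathbf u(t)+\mathbf w(t)\quad\text{on }B_t. \tag{20}
$$

Compare $\tilde u$ with the stationary solution on the torus. Girsanov's theorem, data processing and (19) give
$$
\operatorname{Ent}\big(\operatorname{Law}\tilde{\mathbf u}(t/2)\,\big|\,\pi_L\big)\le L^{k+3}+\tfrac14\,\mathbb E\int_0^{t/2}\|\mathsf g\|_{L^2}^2\,ds\le\Lambda^{C_3}.
$$
If $a$ is small, the time $t_*$ in Corollary 8(a) with $M=\Lambda^{C_3}$ is at most $t/2$ for large $t$. So if the control were switched off at time $t/2$, the law at time $t$ would be within $1/(2L)$ of $\pi_L$.

By Girsanov's theorem, Pinsker's inequality and (19), keeping the control on during $[t/2,t]$ changes this law by at most $C\Lambda^{C_2}e^{-t/8}$ in total variation. For small $a$, it follows that
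$$
\|\operatorname{Law}\tilde{\mathbf u}(t)-\pi_{8t}\|_{\rm TV}\longrightarrow0 .
$$

Finally, take $a<\frac14$, so that $\mathbf w(t)\to0$ on $\{\tau>t\}$ by (18). By (16) and (20), the joint law of any finitely many pairings of $\mathbf u(t)$ with test functions converges to the corresponding law under $\pi_\infty$. The law of $\mathbf u(t)$ does not depend on $t$, so it equals $\pi_\infty$. ∎

## References

[BD] R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures*, Comm. Pure Appl. Math. 77 (2024); arXiv:2202.02295.

[BDL] N. Barashkov, G. Di Gesù, P. Laarne, *$L^2$ convergence rates for singular stochastic wave dynamics*, arXiv:2610.17815.

[BDW] R. Bauerschmidt, B. Dagallier, H. Weber, *Holley–Stroock uniqueness method for the $\varphi^4_2$ dynamics*, arXiv:2504.08606.

[BG] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).

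[BL] N. Barashkov, P. Laarne, *Invariance of $\phi^4$ measure under nonlinear wave and Schrödinger equations on the plane*, arXiv:2211.16111.

[DHYZ] P. Duch, M. Hairer, J. Yi, W. Zhao, *Ergodicity of infinite volume $\Phi^4_3$ at high temperature*, arXiv:2508.07776.

[GKOT] M. Gubinelli, H. Koch, T. Oh, L. Tolomeo, *Global dynamics for the two-dimensional stochastic nonlinear wave equations*, Int. Math. Res. Not. (2022).

[GL] N. Gigli, M. Ledoux, *From log Sobolev to Talagrand: a quick proof*, Discrete Contin. Dyn. Syst. 33 (2013).

[HL] S. Huang, X. Li, *Exponential contraction for underdamped Langevin diffusions with superlinear forces*, arXiv:2608.10876.

[HS] R. Holley, D. Stroock, *Logarithmic Sobolev inequalities and stochastic Ising models*, J. Stat. Phys. 46 (1987).

[JKO] R. Jordan, D. Kinderlehrer, F. Otto, *The variational formulation of the Fokker–Planck equation*, SIAM J. Math. Anal. 29 (1998).

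[LL] B. Li, J. Lu, *Entropic hypocoercivity via the Polchinski flow: an application to the lattice sine-Gordon model*, arXiv:2610.35759.

[Lu] J. Lu, *A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics*, preprint (2026).

[OTWZ] T. Oh, L. Tolomeo, Y. Wang, G. Zheng, *Hyperbolic $P(\Phi)_2$-model on the plane*, arXiv:2211.03735.

[OV] F. Otto, C. Villani, *Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality*, J. Funct. Anal. 173 (2000).

[T] L. Tolomeo, *Ergodicity for the hyperbolic $P(\Phi)_2$-model*, arXiv:2310.02190.

[V] C. Villani, *Topics in Optimal Transportation*, American Mathematical Society, 2003.
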